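\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\setlist[enumerate,1]{label={(\roman*)}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\vol}{\operatorname{vol}}

\title{Pseudo-Holomorphic Lefschetz Fibrations and a\\ Torelli Theorem for Integral Affine Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

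\begin{document}
\maketitle

\section{Introduction}

Forgetting a complex structure is a convenient way to produce symplectic objects. The real part of a holomorphic symplectic form is symplectic, and holomorphic Lagrangians stay Lagrangian. The way back is much harder, because the real objects are flexible, while the holomorphic ones come in finite-dimensional families. In this paper, we find the way back for Lagrangian torus fibrations of the K3 surface. We pursue three goals:
\begin{enumerate}
 \item Deform every such fibration into a holomorphic one.
 \item Classify the integral affine spheres which occur as their bases.
 \item Find such fibrations by pseudo-holomorphic tori when the almost complex structure is not integrable.
\end{enumerate}
Our starting point is Wagner's thesis \cite{Wag25}. It links holomorphic Hamiltonian systems to almost toric fibrations, introduces their pseudo-holomorphic counterparts, and asks when the resulting foliations have compact leaves.

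\subsubsection*{Holomorphic and Almost Toric Fibrations}

A proper holomorphic Lefschetz fibration of a holomorphic symplectic surface $(X,\Omega)$ is almost toric for $\Re\Omega$ (cf.\ \cite[Section 2.1]{Wag25}). If $X$ is closed and there are singular fibers, then $X$ is a K3 surface and the base is a sphere. We call almost toric fibrations over the sphere \textbf{nodal fibrations} (cf.\ Definition \ref{def:nodal}). Most of them are not holomorphic: Their bases depend on $44$ real parameters, while the bases of holomorphic ones depend on only $38$. Nevertheless, the converse of Wagner's observation holds up to deformation:

\begin{maintheorem}[Deformation to a holomorphic fibration]\label{thm:A}
 Let $\pi:(X,\omega)\to S^2$ be a nodal fibration. Then, there is a smooth path $\pi_t$ of nodal fibrations of the same symplectic manifold $(X,\omega)$ such that $\pi_0=\pi$ and $\pi_1$ is a holomorphic Lefschetz fibration for a complex structure in which $\omega$ is the real part of a holomorphic symplectic form.
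\end{maintheorem}

\subsubsection*{Integral Affine Spheres}

Action coordinates equip the base of a nodal fibration with an integral affine structure having $24$ focus-focus singularities, the \textbf{nodes}. We call a sphere with such a structure a \textbf{nodal sphere}. Each node lies on a distinguished line, its eigenline. Two nodal spheres differ by a \textbf{nodal slide} if they are isomorphic after removing from each a segment of an eigenline which contains one node (cf.\ \cite[Section 6.1]{Sym03}).

A nodal sphere $B$ has a cohomological invariant. Let $\iota$ be the inclusion of its regular part and $T_\Z$ the sheaf of integral tangent vectors. Then, $L(B)\coloneqq H^1(B,\iota_\ast T_\Z)$ is isometric to the even unimodular lattice $\Lambda_{2,18}$ of signature $(2,18)$. The translational part of the affine holonomy defines the radiance obstruction or \textbf{period} $v(B)\in L(B)\otimes\R$. It has positive square and does not change under nodal slides. Our main result says that there are no further invariants:

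\begin{maintheorem}[Torelli theorem for nodal spheres]\label{thm:B}
 Two nodal spheres $B$ and $B'$ are related by finitely many nodal slides and an integral affine isomorphism if and only if there is an isometry $L(B)\to L(B')$ mapping $v(B)$ to $v(B')$. The period gives a bijection
 \begin{gather*}
  \{\text{nodal spheres}\}/\text{slides}\ \longrightarrow\ \{v\in\Lambda_{2,18}\otimes\R\mid v^2>0\}/\operatorname{O}(\Lambda_{2,18}).
 \end{gather*}
 Every class contains the base of a holomorphic fibration.
\end{maintheorem}

The period may be irrational, no polarization is assumed, and the $24$ nodes never collide during the slides. Isomorphisms need not preserve orientations. The base of a holomorphic fibration carries a special K\"ahler metric. Hence, every nodal sphere admits, after nodal slides, a Hessian metric solving the real Monge--Amp\`ere equation away from the nodes.

\subsubsection*{Pseudo-Holomorphic Tori}

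A pseudo-holomorphic symplectic manifold in the sense of \cite{Wag25} is a symplectic manifold $(X,\omega)$ with an almost complex structure $J$ satisfying $\omega(J\cdot,J\cdot)=-\omega$. In dimension four, $J$-holomorphic curves are Lagrangian. We prove Theorem \ref{thm:A} by making the fibers of $\pi$ holomorphic for such a $J$, deforming $J$ to an integrable structure, and following the fibers. The same method produces special Lagrangian fibrations without assuming Ricci-flatness:

\begin{maintheorem}[Special Lagrangian tori for all K\"ahler forms]\label{thm:C}
 Let $X$ be a K3 surface with holomorphic symplectic form $\Omega$, let $\kappa$ be any K\"ahler form, and let $F\in H^2(X,\Z)$ be primitive with $F^2=[\kappa]\cdot F=[\Im\Omega]\cdot F=0$. Assume that no integral class of square $-2$ is orthogonal to both $[\kappa]$ and $[\Im\Omega]$. Then, $X$ is a disjoint union of connected closed surfaces of class $F$ on which $\kappa$ and $\Im\Omega$ vanish. At most $24$ of them are singular spheres, and all others are embedded tori.
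\end{maintheorem}

\subsubsection*{Historical Background}

Almost toric fibrations and nodal slides are due to Symington \cite{Sym03}. Leung and Symington \cite{LS10} classified the closed total spaces up to diffeomorphism. Kontsevich and Soibelman \cite{KS06} studied nodal spheres, their periods, and nodal slides (``moving worms'') as a tropical version of K3 surfaces. Engel and Filip announced that the Teichm\"uller space of nodal spheres is a $44$-dimensional manifold with a $24$-dimensional foliation whose leaf space maps to the positive cone (cf.\ \cite{Eng17}). Theorem \ref{thm:B} shows that this map is bijective on the level of moduli spaces.

The closest earlier result we know is the classification of type III Kulikov surfaces up to deformations and elementary modifications by Friedman and Scattone \cite{FS86}. Their dual complexes are triangulated integral affine spheres with integral periods (cf.\ \cite{AET23} for the dictionary). Schmitz \cite{Sch25} proved Symington's conjecture that two toric fibrations of a closed four-manifold are joined by almost toric ones. Nodal fibrations on certain K\"ahler K3 surfaces are constructed in \cite{HK25} and \cite{CG25}. Joyce \cite{Joy03} proposed to study special Lagrangian fibrations for K\"ahler forms which are not Ricci-flat. On non-compact surfaces, they can fail to exist (cf.\ \cite{Yua26}).

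Several of our tools are borrowed. Positive triples come from Donaldson \cite{Don06}, the Hahn--Banach argument follows Sullivan \cite{Sul76} and Harvey--Lawson \cite{HL83}, and the gluing uses the model of Gross and Wilson \cite{GW00}. The deformation theory of curves builds on \cite{McL98} and \cite{HLS97}, the use of twistor directions on \cite{BL00}, and the transversality for jets on \cite{OZ09}. A recent preprint \cite{Ope26} deforms normalized positive triples to hyperk\"ahler ones. We do not use it.

\subsubsection*{Structural Remarks}

Section \ref{sec:partner} constructs a second closed form $\beta$ which vanishes on the fibers. Section \ref{sec:integrable} adds a third form $\eta$ such that $\omega+i\eta$ is holomorphic symplectic and $\beta$ tames its complex structure. Since taming forms are a convex set, $\beta$ can be joined to a Ricci-flat form. Section \ref{sec:deformation} shows that the fibration survives along such a path. The three theorems are proven in Section \ref{sec:periods}. A local computation is moved to Appendix \ref{app:OV}.

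\section{Nodal Fibrations and Their Partners}\label{sec:partner}

This section has two parts. We first discuss deformations of nodal fibrations and normalize the singular fibers. Afterwards, we construct the form $\beta$.

\subsection*{Nodal Fibrations: Basic Definitions}

\begin{definition}[Nodal fibration]\label{def:nodal}
 Let $(X,\omega)$ be a closed connected symplectic four-manifold and $B$ a two-sphere. A smooth surjective map $\pi:X\to B$ with connected fibers is a \textbf{nodal fibration} if its regular fibers are Lagrangian, every fiber contains at most one critical point, and near each critical point there are charts with
 \begin{gather*}
  \omega=\Re(dz_1\wedge dz_2),\quad \pi=z_1z_2.
 \end{gather*}
 A \textbf{deformation} is a smooth path $(\omega_t,\pi_t)$ of nodal fibrations such that $[\omega_t]$ is constant and these charts can locally be chosen smoothly in $t$. Two nodal fibrations are \textbf{equivalent} if they are joined by finitely many deformations and isomorphisms.
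\end{definition}

By Moser's argument, we can make $\omega_t$ constant in any deformation. We identify $H_2(X)$ with $H^2(X)$ and orient $B$. This orients the fibers and defines their class $F$. The manifold $X$ is diffeomorphic to a K3 surface, there are $24$ nodes, and $F$ is primitive (cf.\ \cite{LS10} and \cite{Moi77}). We denote the set of regular values by $B_0$ and put $X_0\coloneqq\pi^{-1}(B_0)$.

Near a node, we may assume that $w\coloneqq 2\pi i z_1z_2$ is an oriented chart on a small disk $D$ (conjugate $z_1$ and $z_2$ otherwise). The Hamiltonian flows of $\Re w$ and $\Im w$ define an action of $\zeta\in\C$ on $N\coloneqq\pi^{-1}(D)$, given by $(e^{-2\pi i\zeta}z_1,e^{2\pi i\zeta}z_2)$ near the critical point. Acting on a Lagrangian section $\{z_2=\text{const}\}$ yields a local diffeomorphism $\Psi:D\times\C\to N$ with $\Psi^\ast\omega=\Re(dw\wedge d\zeta)$. Its image is the complement of the critical point. By \cite{VN03}, action coordinates are given by
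\begin{gather}\label{eq:actions}
 u_1=\Re w,\quad u_2=\Re\frac{w\log w-w}{2\pi i}+S(w),
\end{gather}
where $S$ is smooth and $S(0)=0$. The stabilizer over $w\neq0$ is $\Z+\tau(w)\Z$, where $\Re(\tau\,dw)=du_2$. The differential $dS$ is read off from the flow between two fixed sections, so $S$ depends smoothly on parameters. For small $D$, the function $u_2$ is strictly monotone on each vertical segment, and \eqref{eq:actions} identifies $D$ with a neighborhood of the node in the standard focus-focus plane. The eigenline is $\{u_1=0\}$.

\begin{lemma}[Deformations are nodal slides]\label{lem:slides}
 The bases of equivalent nodal fibrations are related by nodal slides and an isomorphism.
\end{lemma}

\begin{proof}
 It suffices to compare the times $t_0$ and $t$ of a deformation for $t$ near $t_0$. Identify the bases such that the nodes and the charts $w$ do not depend on $t$. Let $K\subset B$ be the complement of open disks around the nodes, smaller than the disks $D$. The affine structures on $K$ have the same linear holonomy. The class of their translational holonomy is determined by the restriction of $[\omega_t]$ to $\pi_t^{-1}(K)$, so it is constant. Thus, there are developing maps $u^t$, smooth in $t$, with the same holonomy. Solving $u^t\circ f_t=u^{t_0}$ gives an integral affine embedding $f_t:K\to B_t$ close to the inclusion.

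 Near a boundary circle of $K$, express $f_t$ in the coordinates \eqref{eq:actions} for $t_0$ and $t$. It is an affine map with trivial linear part which commutes with the monodromy, i.e., a small translation along the eigenline. This translation is an isomorphism between the complements of two short segments of the eigenline. Hence, $B_t$ arises from $B_{t_0}$ by one slide of each node.
\end{proof}

\begin{lemma}[Normalization of singular fibers]\label{lem:normal}
 Every nodal fibration can be deformed such that each singular fiber has a neighborhood $N_p=\pi^{-1}(D_p)$ with a complex structure and a holomorphic symplectic form $\Omega_p$ for which $\omega=\Re\Omega_p$ and $w\circ\pi$ is holomorphic.
\end{lemma}

\begin{proof}
 If $S$ is harmonic, then $\tau$ is holomorphic. In this case, the complex structure of $D\times\C$ and the form $dw\wedge d\zeta$ descend along $\Psi$. Near the critical point, they agree with the structures given by $(z_1,z_2)$ on $\{z_2\neq0\}$, so they extend over this point.

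 It remains to make $S$ harmonic. Choose $\vartheta:N\to\R/\Z$ constant near the critical point, with degree $0$ on the cycle $\zeta\in[0,1]$ and degree $1$ on the cycle $\zeta\in[0,\tau]$. Let $S_1$ be the linear part of $S$, let $\chi$ be a bump function equal to $1$ near $0$, and put $G\coloneqq\chi(w/\delta)(S_1-S)$. As $dG=O(\delta)$, the forms
 \begin{gather*}
  \omega_s\coloneqq\omega+s\,d(G\,d\vartheta),\quad s\in[0,1],
 \end{gather*}
 are symplectic for small $\delta$. They are cohomologous, vanish on the fibers, and equal $\omega$ near the critical point. Their actions are $u_1$ and $u_2+sG$. For $s=1$, the function $S+G$ is linear near $0$.
\end{proof}

From now on until the end of Section \ref{sec:integrable}, we assume this normalization. Writing $\zeta=\theta_1+\tau\theta_2$, we have $\Omega_p=dw\wedge d\zeta$ and $\omega=\sum_k du_k\wedge d\theta_k$.

\subsection*{Existence of Partners}

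Over $B_0$, action-angle coordinates give local torus actions. Invariance under these actions and averaging over them are defined globally on $X_0$. The forms $\Omega_p$ are invariant.

\begin{definition}[Partner]
 Let $\mathcal{Z}$ be the space of closed two-forms $\beta$ on $X$ which are invariant on $X_0$, satisfy $[\beta]\cdot F=0$, and equal $c_p\Im\Omega_p$ near each singular fiber for some $c_p\in\R$. In action-angle coordinates, such a form reads
 \begin{gather*}
  \beta=-\sum_k (du_k\circ A)\wedge d\theta_k+\pi^\ast\sigma,
 \end{gather*}
 where $A\in\Gamma\operatorname{End}(TB_0)$ is closed as a $TB_0$-valued one-form. We call $\beta$ a \textbf{partner} of $\omega$ if $(\xi,A\xi)$ is a positive basis for every non-zero $\xi\in TB_0$.
\end{definition}

For $\beta=\Im\Omega_p$, the tensor $A$ is the complex structure $j$ of the chart $w$. Hence, a partner has $c_p>0$. Since $(\beta+\lambda\omega)^2=\det(\lambda-A)\,\omega^2$ for $\lambda\in\R$, the wedge product is positive definite on the span of $\omega$ and a partner at every point of $X$.

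The space $\mathcal{Z}$ is large in the following ways:
\begin{enumerate}[label=(Z\arabic*)]
 \item Every closed $A$ with compact support comes from an element of $\mathcal{Z}$ with compact support in $X_0$. Indeed, replace $d\theta_k$ by an invariant connection form. The curvature term in $d\beta$ is a three-form on $B_0$ and vanishes.
 \item Every class in $F^\perp\subset H^2(X,\R)$ is represented by an element of $\mathcal{Z}$ with compact support in $X_0$. Indeed, $H_2(N_p)$ is generated by $F$, so the class has a representative supported in $X_0$. Averaging does not change its compactly supported class, by the Mayer--Vietoris argument over $B_0$.
 \item Some element of $\mathcal{Z}$ has $c_p=1$ for all $p$. Indeed, write $\Im\Omega_p=d\lambda_p$, cut off $\lambda_p$, and average the exterior derivative.
\end{enumerate}

\begin{proposition}[Partners exist]\label{prop:partner}
 The form $\omega$ has a partner. The classes of its partners form an open subset of $F^\perp$.
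\end{proposition}

\begin{proof}
 Openness follows from (Z2). For existence, the idea is that an obstruction would be the Hessian of a convex function on $B$.\\

 \noindent\textbf{Step 1: Separation.} Let $\vol$ be the parallel area form of $B_0$. Choose a metric on $B_0$ which equals $\vol(\cdot,j\cdot)$ near the nodes. Compactify its unit circle bundle by one point for each node, and call the result $P$. For $\beta\in\mathcal{Z}$, the function $q_\beta(\xi)\coloneqq\vol(\xi,A\xi)$ equals $c_p$ near the node $p$. It is therefore continuous on $P$, and $\beta$ is a partner if and only if $q_\beta>0$.

 Assume that there is no partner. By the Hahn--Banach theorem, some probability measure $m$ on $P$ annihilates all $q_\beta$. In oriented affine charts of $B_0$, pushing forward $\xi^i\xi^j\,m$ gives a positive semi-definite matrix of measures $T^{ij}$. By (Z1), the current
 \begin{gather*}
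  A\mapsto\int T^{ij}\epsilon_{ik}A^k_j
 \end{gather*}
 vanishes on all closed $TB_0$-valued one-forms with compact support. Here, $\epsilon$ is the Levi-Civita symbol. De Rham's theorem for the flat bundle $TB_0$ gives a one-form $\lambda$ on $B_0$ with distributional coefficients such that this current is $A\mapsto\langle\lambda,dA\rangle$. Integration by parts yields
 \begin{gather*}
  \partial_l\lambda_k=T^{ij}\epsilon_{ik}\epsilon_{jl}.
 \end{gather*}
 The right-hand side is symmetric and positive semi-definite. Thus, $\lambda$ is closed and its local primitives are convex functions.\\

 \noindent\textbf{Step 2: The nodes.} Consider a small square $|\Re w|,|\Im w|\leq\delta$ around a node. Let $f_\pm$ be primitives of $\lambda$ on the half-squares $\pm\Re w\geq0$ minus the origin. Each vertical segment with $\Re w\neq0$ is a straight line with affine parameter $u_2$, so $f_\pm$ is convex on it. By continuity, $f_\pm$ satisfies the convexity inequality for any three points of the punctured segment $\Re w=0$, including points on different sides of the origin. Consequently, $f_\pm$ extends to a continuous convex function on this segment.

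 The difference $f_+-f_-$ is constant on each half of the segment. By continuity at the origin, the two constants agree. Hence, $\lambda$ has no period around any node. Since $B$ is a sphere, $\lambda=df$ for a global function $f$ on $B_0$.\\

 \noindent\textbf{Step 3: Maximum principle.} Convexity on vertical segments bounds $f$ on each punctured square by its values on the horizontal sides. Thus, $f$ attains its maximum on $B_0$. A convex function is constant near an interior maximum, so $f$ is constant and $T=0$. This means that $m$ is concentrated at the nodes. The form from (Z3) now gives $\int q_\beta\,dm=1$, a contradiction.
\end{proof}

\section{Construction of an Integrable Structure}\label{sec:integrable}

In this section, we complete $\omega$ and a partner by a third closed form. We first recall some linear algebra (cf.\ \cite{Don06}).

\begin{definition}[Positive triple]
 Three closed two-forms $(\omega,\beta,\eta)$ on an oriented four-manifold are a \textbf{positive triple} if every non-trivial linear combination of them has positive square at every point.
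\end{definition}

A positive triple determines a unique almost complex structure $J$ which is tamed by $\eta$ and for which $\omega$ and $\beta$ are anti-invariant. A tangent plane is $J$-invariant if and only if $\omega$ and $\beta$ vanish on it. The form $\Omega_J\coloneqq\omega-i\omega(J\cdot,\cdot)$ has type $(2,0)$, so $c_1(J)=0$, and
\begin{gather}\label{eq:fg}
 \Im\Omega_J=f\beta+g\omega
\end{gather}
with functions $f$ and $g$, where $f$ vanishes nowhere. A closed complex two-form $\Omega$ with $\Omega^2=0$ and $\Omega\wedge\overline{\Omega}>0$ is holomorphic symplectic for a unique integrable complex structure (cf.\ \cite{Ver15} and \cite[Section 2.2]{Wag25}).

\begin{proposition}[Third form]\label{prop:eta}
 Let $\beta$ be a partner of $\omega$. Then, there is a closed form $\eta$ with $[\eta]\cdot F>0$ such that $(\omega,\beta,\eta)$ is a positive triple, $\eta\wedge\omega=0$, and $\eta^2=\omega^2$.
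\end{proposition}

\begin{proof}
 We solve the equations with fibers of small area $\eps$, first on $X_0$, then on $X$ up to an exponentially small error, and finally exactly.\\

 \noindent\textbf{Step 1: The regular part.} We need a closed invariant form $\rho$ on $X_0$ with fiber integral $1$ which equals $d\theta_1\wedge d\theta_2$ near the singular fibers and satisfies $\rho\wedge\omega=0$.

 Start with a closed form on $X$ of fiber integral $1$. The group $H_2(N_p\cap X_0,\R)$ is spanned by a fiber and a torus $\{\theta_2=0,\,|w|=\text{const}\}$. This torus bounds in $N_p$, and $d\theta_1\wedge d\theta_2$ vanishes on it. Hence, our form differs from $d\theta_1\wedge d\theta_2$ by an exact form on $N_p\cap X_0$. Cutting off a primitive and averaging gives all properties except the last one.

 We now have $\rho\wedge\omega=h\,\omega^2$ with $h\in C^\infty_c(B_0)$. By (Z2), we can add a compactly supported invariant representative of a multiple of $[\omega]$ to achieve $\int h\,\omega^2=0$. Then, $h$ is the divergence of a compactly supported vector field on $B_0$ with respect to $\vol$. An invariant lift $Y$ of this field satisfies $L_Y\omega\wedge\omega=\frac12h\,\omega^2$. Replacing $\rho$ by $\rho-2L_Y\omega$ gives the desired form.

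 By invariance, there is a unique two-form $\sigma_\eps$ on $B_0$ with $2\eps\rho\wedge\pi^\ast\sigma_\eps=\omega^2-\eps^2\rho^2$. The closed form $\eta^0_\eps\coloneqq\eps\rho+\pi^\ast\sigma_\eps$ satisfies
 \begin{gather*}
  \eta^0_\eps\wedge\omega=0,\quad(\eta^0_\eps)^2=\omega^2,\quad\eta^0_\eps\wedge\beta=\eps\rho\wedge\beta.
 \end{gather*}
 Near the singular fibers, it equals $\eps\,d\theta_1\wedge d\theta_2+\eps^{-1}\Im\tau\,dw_1\wedge dw_2$, where $w=w_1+iw_2$.\\

 \noindent\textbf{Step 2: Gluing.} We call an $\eps$-dependent triple \textbf{polynomially bounded} if there is an $n$ such that, for small $\eps$, every point is the center of a coordinate ball of radius $\eps^n$ on which the coefficients of the forms have $C^4$-norm at most $\eps^{-n}$ and the coefficient of $\omega^2$ is at least $\eps^n$.

 Fix a small $r$. Lemma \ref{lem:OV} provides K\"ahler forms $\eta_{p,\eps}$ over $|w|<2r$ with $\eta_{p,\eps}^2=\omega^2$. Over $r/2\leq|w|\leq r$, they equal $\eta^0_\eps+d\mu_\eps$, where $\mu_\eps=O(e^{-c/\eps})$ in every $C^k$-norm. Cutting off $\mu_\eps$ gives a closed form $\eta_\eps$ on $X$ with fiber integral $\eps$ such that:
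 \begin{enumerate}
  \item The forms $\eta_\eps\wedge\omega$ and $\eta_\eps^2-\omega^2$ are supported over the annuli and exponentially small in every $C^k$-norm.
  \item The Gram matrix of $(\omega,\beta,\eta_\eps)$ relative to $\omega^2$ is bounded and positive definite, uniformly in $\eps$. Indeed, it is $\operatorname{diag}(1,c_p^2,1)$ over $|w|\leq r/2$. Elsewhere, it converges to a block matrix made of $1$ and the Gram matrix of $(\omega,\beta)$.
  \item The triple is polynomially bounded.
 \end{enumerate}

 \noindent\textbf{Step 3: Correction.} Equip $X$ with the metric whose volume form is $\omega^2/2$ and whose self-dual forms are spanned by the triple. Its coefficients are cubic polynomials in those of the orthonormalized triple, divided by the coefficient of $\omega^2$. By (ii) and (iii), the metric and its inverse satisfy polynomial bounds in the same charts.

 Hodge theory decomposes a self-dual form as $\varphi=\varphi_0+d^+a$ with $\varphi_0$ harmonic. Put $R\varphi\coloneqq\varphi_0+da$. This form is closed and has self-dual part $\varphi$. Stokes' theorem gives $\|da\|^2_{L^2}=2\|d^+a\|^2_{L^2}$, so
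 \begin{gather*}
  \|R\varphi\|_{L^2}\leq\sqrt2\,\|\varphi\|_{L^2}.
 \end{gather*}
 Moreover, $(d+d^\ast)R\varphi=-2\ast d\varphi$. Interior Schauder estimates on balls of polynomially small radius now bound the norm of $R$ on $C^{1,\alpha}$ by $\eps^{-n'}$ for some $n'$.

 We look for $\eta=\eta_\eps+R\varphi$ with
 \begin{gather*}
  \varphi\wedge\omega=-\eta_\eps\wedge\omega,\quad\varphi\wedge\beta=0,\quad 2\varphi\wedge\eta_\eps=\omega^2-\eta_\eps^2-(R\varphi)^2.
 \end{gather*}
 By (ii), this system has the form $\varphi=E+Q(R\varphi,R\varphi)$, where $E$ is exponentially small and $Q$ is bilinear with polynomially bounded coefficients. For small $\eps$, the right-hand side is a contraction on an exponentially small ball in $C^{1,\alpha}$. Its fixed point is smooth by elliptic regularity, because the equation for $R\varphi$ is a small quasi-linear perturbation of $d+d^\ast$. The first and third equation say $\eta\wedge\omega=0$ and $\eta^2=\omega^2$. As $R\varphi$ is exponentially small, the triple stays positive and $\eta$ stays positive on the fibers.
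\end{proof}

The fibers of $\pi$ are holomorphic for the structure $J$ of this triple. Near the singular fibers, $J$ is the complex structure of Lemma \ref{lem:normal}. The integrable structure defined by $\omega+i\eta$ is a different one.

\section{Deformation of Pseudo-Holomorphic Fibrations}\label{sec:deformation}

We now follow the fibers along a path of positive triples. We first show that the $24$ singular fibers persist. Afterwards, we make the triples integrable near them, which lets us avoid any gluing analysis for curves. Lastly, we fill the complement with tori.

Throughout this section, $X$ is the K3 manifold, $F$ is a primitive class with $F^2=0$, and $v\in F^\perp$ is a fixed real class. By a \textbf{curve}, we mean the image of a simple $J$-holomorphic map from a closed connected Riemann surface. Gromov compactness, positivity of intersections, and the adjunction formula are used as in \cite{MS12}.

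\begin{definition}[Admissible and fibered triples]\label{def:adm}
 A positive triple is \textbf{admissible} if $[\omega]=v$, $[\beta]\cdot F=0$, $[\eta]\cdot F>0$, and $F$ is not a sum of two or more integral classes $C$ with
 \begin{gather}\label{eq:C}
  C^2\geq-2,\quad C\cdot v=C\cdot[\beta]=0,\quad C\cdot[\eta]>0.
 \end{gather}
 It is \textbf{fibered} if, in addition, $\omega$ has a nodal fibration $\pi$ whose fibers are curves of class $F$ such that, near each singular fiber, the functions $f,g$ in \eqref{eq:fg} are constant and $\pi$ is holomorphic in some chart of the base.
\end{definition}

Note that constancy of $f$ and $g$ makes $\Omega_J$ closed and $J$ integrable. Adding exact forms does not affect admissibility, as long as the triple stays positive.

\subsection*{Curves in the Fiber Class}

\begin{lemma}[Curves of class $F$]\label{lem:curves}
 For an admissible triple, the following holds:
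 \begin{enumerate}
  \item Every stable map of class $F$ has exactly one non-constant component, and this component is simple.
  \item A curve of class $F$ is an embedded torus or a sphere with one singular point. An immersed sphere has one transverse double point. Distinct curves of class $F$ are disjoint.
  \item An immersed sphere of class $F$ deforms uniquely and smoothly in any smooth family of admissible triples.
  \item A torus of class $F$ has a neighborhood fibered by such tori. This fibration deforms smoothly in any such family.
 \end{enumerate}
\end{lemma}

\begin{proof}
 By adjunction and $c_1=0$, the class of a curve satisfies \eqref{eq:C}. This proves (i). Statement (ii) follows from $F^2=0$, adjunction, and positivity of intersections.

 Let $\Sigma$ be an immersed curve of class $F$. Nearby immersions, parameterized by normal fields $\nu$, are curves if and only if they pull back $\omega$ and $\beta$ to zero. These pullbacks are always exact, since $v\cdot F=[\beta]\cdot F=0$. We therefore obtain a map from $C^{1,\alpha}$ normal fields to pairs of exact two-forms of class $C^{0,\alpha}$. The form $a\coloneqq\iota_\nu\omega$ identifies normal fields with one-forms on $\Sigma$. By \eqref{eq:fg}, the linearization is
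 \begin{gather*}
  a\mapsto\left(da,\ -d\big(f^{-1}(a\circ j+ga)\big)\right).
 \end{gather*}
 For $a=d\phi$, the second entry is a scalar elliptic operator of second order without a term of order zero. Its kernel consists of the constants. It has index $0$, so its image consists of all exact forms. Hence, the linearization is onto, and its kernel contains exactly one form in each class of $H^1(\Sigma,\R)$. The implicit function theorem gives (iii) and a two-parameter family in (iv).

 A non-zero element of the kernel is locally the differential of a non-constant solution of the scalar equation. Its zeros are isolated and have negative index (cf.\ \cite{HW53}). On a torus, there are no zeros by the Poincar\'e--Hopf theorem. Thus, the family fibers a neighborhood of $\Sigma$.
\end{proof}

\begin{lemma}[Persistence of the spheres]\label{lem:spheres}
 Let $(\omega_t,\beta_t,\eta_t)$, $t\in[0,1]$, be a smooth path of admissible triples which is fibered at $t=0$. After adding small exact forms to $\omega_t$ and $\beta_t$ which vanish for $t\in\{0,1\}$, there are exactly $24$ spheres of class $F$ for each $t<1$. They are immersed and depend smoothly on $t$. If the triple at $t=1$ is fibered, this also holds for $t=1$.
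\end{lemma}

\begin{proof}
 For a fibered triple, the curves of class $F$ are the fibers, by Lemma \ref{lem:curves} (ii). It suffices to arrange that all spheres with $0<t<1$ are immersed. Indeed, the space of spheres is then proper over the parameter interval by Lemma \ref{lem:curves} (i) and a covering by (iii). The Cauchy--Riemann operator is not onto for our triples, so we add two parameters.\\

 \noindent\textbf{Step 1: Setup.} Let $\mathcal{E}$ be a separable Banach space of smooth paths $\xi=(\lambda_t,\mu_t)$ of pairs of one-forms vanishing for $t\in\{0,1\}$, dense among all such paths. Floer's $C_\eps$-spaces have this property. For small $\xi\in\mathcal{E}$ and $a\in\R^2$, let $J$ be the structure of the triple
 \begin{gather*}
  (\hat\omega,\hat\beta,\eta_t)\coloneqq(\omega_t+d\lambda_t+a_1\eta_t,\ \beta_t+d\mu_t+a_2\eta_t,\ \eta_t).
 \end{gather*}
 For $0<t<1$ and maps $u:\PP^1\to X$ of class $F$ in $W^{k,p}$, where $k\geq3$ and $p>2$, consider the equations
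 \begin{gather}\label{eq:cusp}
  \bar\partial_Ju=0,\quad\partial_Ju(0)=0.
 \end{gather}
 Integrating $u^\ast\hat\omega$ and $u^\ast\hat\beta$ shows that every solution has $a=0$. In particular, $u$ is simple.\\

 \noindent\textbf{Step 2: The linearization is onto.} First, vary only $u$ and $\xi$. We claim that the cokernel has dimension at most two. A functional annihilating the image is a pair $(\psi,c)$ of a distribution and a covector. On $\PP^1\setminus\{0\}$, the distribution $\psi$ solves the adjoint of the linearized operator $D_u$, so it is smooth and obeys unique continuation.

 Let $U\subset\PP^1\setminus\{0\}$ be a small disk of injective points. Every antilinear variation of $J$ along $u(U)$ with compact support is induced by a compactly supported variation of $(\hat\omega,\hat\beta)$ along $u(U)$, which we can choose to depend linearly on it. This holds because positive planes in $\Lambda^2$ correspond diffeomorphically to almost complex structures up to sign. Such a field of two-forms is the restriction of an exact form supported near $u(U)$ as soon as its integral over $U$ vanishes. Hence, $\psi|_U$ annihilates all compactly supported $(0,1)$-forms satisfying two linear conditions, and $\psi|_U$ lies in a space of dimension at most two.

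 If $\psi|_U=0$, then $\psi$ is supported at $0$. If it were non-zero of order $l$, the functional $\psi\circ D_u$ would have order $l+1$, and each of its top-order terms would contain a $\bar z$-derivative. It could not cancel the functional given by $c$, whose only term of positive order is a $z$-derivative. Thus, $\psi=0$ and then $c=0$. This proves the claim.

 The images of $\partial_Ju$ and $\bar\partial_Ju$ lie in complex lines, on which $\hat\omega$ vanishes. Every map $u$ of class $F$ therefore satisfies
 \begin{gather*}
  \int\hat\omega(\partial_Ju\wedge\bar\partial_Ju)=\int u^\ast\hat\omega=a_1\,[\eta_t]\cdot F,
 \end{gather*}
 and similarly for $\hat\beta$ and $a_2$. Differentiating at a solution gives two functionals on the target. They vanish on the variations of $u$ and $\xi$ and are independent on the variations of $a$. Hence, the latter span the cokernel.\\

 \noindent\textbf{Step 3: Dimension count.} By the Sard--Smale theorem, there are arbitrarily small $\xi$ for which the solutions $(t,a,u)$ of \eqref{eq:cusp} form a manifold. Since $D_u$ has index $4$, its dimension is $1+2+4-4=3$. The four-dimensional group of M\"obius transformations fixing $0$ acts freely on it, so it is empty.
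\end{proof}

\subsection*{Straightening the Singular Fibers}

Our local model is the Tate curve $q:Y\to\{|q|<1\}$ with fibers $\C^\times/q^\Z$ and nodal fiber $S_\ast$. It has a holomorphic symplectic form $\Omega_\ast$ and coordinates near the double point with $q=z_1z_2$ and $\Omega_\ast=dz_1\wedge dz_2$. Fiberwise inversion exchanges the two branches of $S_\ast$. Near a reduced irreducible nodal fiber, every elliptic fibration is isomorphic to $Y$ (cf.\ \cite[Chapter V]{BHPV04}), and every holomorphic symplectic form is $k(q)\Omega_\ast$ with $k(0)\neq0$. Let $K'=k$ and $K(0)=0$. Then,
\begin{gather}\label{eq:darboux}
 \hat z_1\coloneqq z_1K(q)/q\quad\text{satisfies}\quad k(q)\Omega_\ast=d\hat z_1\wedge dz_2,\quad K(q)=\hat z_1z_2.
\end{gather}
These are charts as in Definition \ref{def:nodal}, and they depend smoothly on $k$.

\begin{lemma}[Straightening]\label{lem:straight}
 Consider a path as produced by Lemma \ref{lem:spheres} which is fibered at both ends. Let $S_t$ be one of its $24$ families of spheres. One can add exact forms to $\omega_t$ and $\beta_t$, supported arbitrarily close to $S_t$ and vanishing for $t\in\{0,1\}$, such that the triples stay positive and the following holds. There are $J_t$-holomorphic embeddings $\psi_t$ of a neighborhood of $S_\ast$ into $X$ and holomorphic functions $k_t$, both smooth in $t$, with
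 \begin{gather*}
  \psi_t(S_\ast)=S_t,\quad\psi_t^\ast\omega_t=\Re(k_t(q)\Omega_\ast).
 \end{gather*}
\end{lemma}

\begin{proof}
 We transport the model to $X$ such that it is close to the given structure along $S_t$, and then interpolate.\\

 \noindent\textbf{Step 1: The embeddings.} Since the ends are fibered, we are given $\psi_0,\psi_1$ and $k_0,k_1$. Choose maps $s_t:S_\ast\to S_t$, smooth in $t$, which are induced by biholomorphisms of the normalizations. Each $s_t$ is unique up to $\C^\times$ and the exchange of the branches. After composing $\psi_1$ with the inversion if necessary, we can therefore arrange $s_t=\psi_t|_{S_\ast}$ for $t\in\{0,1\}$.

 At the double point, the derivatives of $s_t$ along the two branches define a complex linear isomorphism $M_t$ of tangent spaces. Define $k_t(0)$ by $M_t^\ast\Omega_{J_t}=k_t(0)\Omega_\ast$. Extend these values to a smooth family of germs $k_t$ joining $k_0$ and $k_1$.

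 Next, extend $M_t$ to a continuous family of complex linear maps $M_{t,y}:T_yY\to T_{s_t(y)}X$, $y\in S_\ast$. We require that they extend $ds_t$, satisfy $M_{t,y}^\ast\Omega_{J_t}=k_t(0)\Omega_\ast$, and equal $d\psi_t$ for $t\in\{0,1\}$. At each point, these conditions define an affine space. Local solutions exist, since we can take any continuous transverse vector and rescale it by a complex factor. Near the double point, we use the direction of the other branch. A partition of unity gives the family $M_{t,y}$.

 For every $\delta>0$, there is a smooth family of maps $\psi_t$ extending $s_t$, with the given ends, such that $|d\psi_t-M_t|<\delta$ along $S_\ast$. Locally, such maps exist by continuity. Near the double point, one takes $s_t(z_1,0)+s_t(0,z_2)$ in a centered chart of $X$. To patch the local maps, embed $X$ into Euclidean space, average with a partition of unity, and project back. As all local maps agree on $S_\ast$, their derivatives along $S_\ast$ are simply averaged. For small $\delta$, the maps $\psi_t$ embed a neighborhood of $S_\ast$.\\

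 \noindent\textbf{Step 2: The local pair.} At the ends, we have $\beta_t=c_t\Im\Omega_{J_t}+c_t'\omega_t$ near $S_t$ with constants $c_t$ and $c'_t$, where $c_t$ has the sign of $f$. Interpolate these constants linearly in $t$ and put
 \begin{gather*}
  \tilde\omega_t\coloneqq\psi_{t\ast}\Re(k_t\Omega_\ast),\quad\tilde\beta_t\coloneqq c_t\,\psi_{t\ast}\Im(k_t\Omega_\ast)+c_t'\tilde\omega_t.
 \end{gather*}
 Along $S_t$, this pair is $O(\delta)$-close to $(\omega_t,\,c_tf\beta_t+(c_tg+c_t')\omega_t)$. As $c_tf>0$, every pair on the segment from $(\omega_t,\beta_t)$ to the latter pair spans the same plane. Set $\gamma\coloneqq(\tilde\omega_t-\omega_t,\tilde\beta_t-\beta_t)$ and fix a small $\delta$. By compactness, there is a $\delta_0>0$ such that, near $S_t$, every pair within $\delta_0$ of
 \begin{gather}\label{eq:segment}
  (\omega_t,\beta_t)+\chi\gamma,\quad\chi\in[0,1],
 \end{gather}
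 forms a positive triple with $\eta_t$. The pair $\gamma$ is closed, pulls back to zero on $S_t$, and vanishes for $t\in\{0,1\}$.\\

 \noindent\textbf{Step 3: Interpolation.} We use logarithmic cutoffs. These are functions $\chi:[0,\infty)\to[0,1]$ which equal $1$ near $0$, have arbitrarily small support, and for which $\sup|x\chi'(x)|$ is arbitrarily small.

 Near the double point, use the coordinates $z=(z_1,z_2)$ and let $\lambda$ be the radial primitive of $\gamma$. It is $O(|z|)$ and pulls back to zero on both axes. Add $d(\chi_1(|z|)\lambda)$ to $(\omega_t,\beta_t)$. The result is arbitrarily close to \eqref{eq:segment} with $\chi=\chi_1$. The remaining difference $\gamma'$ vanishes on a ball around the double point and still pulls back to zero on $S_t$.

 Removing a smaller ball from $S_t$ leaves an embedded cylinder. On a thin tubular neighborhood of it, let $\lambda'$ be the fiberwise radial primitive of $\gamma'$. It is $O(x)$, where $x$ is the distance to the cylinder, and it vanishes near the ends of the cylinder. Add $d(\chi_2(x)\lambda')$. The result equals $(\tilde\omega_t,\tilde\beta_t)$ near $S_t$ and is arbitrarily close to \eqref{eq:segment} with $\chi=\chi_1+\chi_2(1-\chi_1)$. All cutoffs can be chosen independently of $t$. The new triple is positive, and near $S_t$ its almost complex structure is that of $Y$.
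\end{proof}

\subsection*{Continuation of Fibrations}

\begin{theorem}[Continuation]\label{thm:cont}
 If two fibered triples are joined by a smooth path of admissible triples, then their nodal fibrations are equivalent.
\end{theorem}

\begin{proof}
 Apply Lemma \ref{lem:spheres}, and then Lemma \ref{lem:straight} to all $24$ families. Let $\Sigma_t$ be the union of these $24$ spheres. Let $I\subset[0,1]$ be the set of times at which every point of $X\setminus\Sigma_t$ lies on a torus of class $F$. We have $0\in I$. For $t\in I$, Lemma \ref{lem:curves} shows that $X\setminus\Sigma_t$ is a torus bundle over a connected open surface. In particular, $\pi_2(X\setminus\Sigma_t)=0$.

 The set $I$ is open. Indeed, neighborhoods of $\Sigma_t$ of uniform size are fibered by the models, and their compact complement is covered by finitely many of the persistent fibrations from Lemma \ref{lem:curves} (iv).

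 To see that $I$ is closed, let $t_n\in I$ converge to $t$ and pick $x\notin\Sigma_t$. By Gromov compactness, a subsequence of the tori through $x$ converges to a curve of class $F$ through $x$. This curve is disjoint from $\Sigma_t$, hence from $\Sigma_{t_n}$ for large $n$. If it were a sphere, it would be null-homotopic in $X\setminus\Sigma_{t_n}$, contradicting $F\neq0$. Thus, it is a torus and $t\in I$.

 We conclude $I=[0,1]$. The space of pairs consisting of a time and a curve of class $F$ is a compact three-manifold. Its charts come from Lemma \ref{lem:curves} (iv) and from the functions $q\circ\psi_t^{-1}$. It submerses onto $[0,1]$, so it is a product by Ehresmann's theorem. This yields smooth maps $\pi_t:X\to S^2$ with $\omega_t$-Lagrangian fibers. By \eqref{eq:darboux}, they form a deformation. At the ends, they agree with the given fibrations up to diffeomorphisms of the base.
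\end{proof}

\begin{corollary}[Curves fill $X$]\label{cor:fill}
 If a triple is joined to a fibered one by a smooth path of admissible triples, then $X$ is the disjoint union of its curves of class $F$. At most $24$ of them are spheres.
\end{corollary}

\begin{proof}
 Put the fibered triple at $t=0$ and apply Lemma \ref{lem:spheres}, without straightening. The set $\{(t,x)\mid t<1,\ x\notin\Sigma_t\}$ is connected. The pairs for which $x$ lies on a torus of class $F$ form a non-empty open subset. This subset is closed by Gromov compactness, since $\Sigma_t$ contains all spheres of class $F$. Hence, the curves cover $X$ for $t<1$, and by compactness also for $t=1$. Choose $t_n\to1$ such that the $24$ spheres converge. Any sphere at $t=1$ other than their limits would lie in $X\setminus\Sigma_{t_n}$ for large $n$, which is impossible as before.
\end{proof}

\section{Periods}\label{sec:periods}

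In the first part of this section, we show that the equivalence class of a holomorphic fibration depends only on very little data. In the second part, we prove the main theorems. We use the following standard facts about a complex K3 surface $Z$ (cf.\ \cite{Huy16}, Chapters 2, 7, 8, and 17). A \textbf{root} is an integral class of square $-2$.
\begin{enumerate}[label=(K\arabic*)]
 \item $Z$ is K\"ahler. A real $(1,1)$-class of positive square is K\"ahler if it pairs positively with one K\"ahler class and with all curves. Every K\"ahler class contains a Ricci-flat form.
 \item The period map is surjective and identifies the Kuranishi space with an open subset of the period domain. A Hodge isometry which maps some K\"ahler class to a K\"ahler class is induced by an isomorphism.
 \item If $0\neq C\in\Pic Z$ and $C^2\geq-2$, then $C$ or $-C$ is effective. A primitive isotropic class in $\Pic Z$ becomes nef after a change of sign and reflections in roots of $\Pic Z$. It is then the fiber class of an elliptic fibration without multiple fibers.
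\end{enumerate}

\subsection*{Holomorphic Fibrations with Fixed Real Period}

Let $\Lambda$ be the K3 lattice, $F\in\Lambda$ primitive and isotropic, and $v\in F^\perp$ a real class with $v^2>0$. Set
\begin{gather*}
 \mathcal{Q}\coloneqq\{b\in\Lambda\otimes\R\mid b\cdot F=b\cdot v=0,\ b^2=v^2\}.
\end{gather*}
Modulo $F$, the form on $F^\perp\cap v^\perp$ has signature $(1,18)$. Hence, $\mathcal{Q}$ has two components, exchanged by $b\mapsto-b$. Each is the product of a hyperbolic space and the line $\R F$. The roots orthogonal to $v$ and $F$ cut out a locally finite set of \textbf{walls} in $\mathcal{Q}$.

\begin{definition}[Models and good classes]
 A \textbf{model} of $b\in\mathcal{Q}$ is a marked K3 surface $Z$ with a holomorphic form $\Omega$ of class $v+ib$ and an elliptic fibration $\pi$ of fiber class $F$. We call $b$ \textbf{good} if a model has $\Pic Z=\Z F$ and only nodal singular fibers.
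\end{definition}

Models exist by (K2) and (K3). To change the sign of $F$, one negates both the marking and $\Omega$. If $b$ lies on no wall, all fibers are irreducible. If $\Pic Z=\Z F$, then there are no roots in $\Pic Z$, and the model is unique by (K1) and (K2). For good $b$, the pair $(\Re\Omega,\pi)$ is a nodal fibration by \eqref{eq:darboux}. We denote its equivalence class by $\mathcal{C}(v,b,F)$. This class is invariant under isometries of the data. Passing to the conjugate complex structure shows
\begin{gather}\label{eq:conj}
 \mathcal{C}(v,b,F)=\mathcal{C}(v,-b,-F).
\end{gather}

\begin{lemma}[Holomorphic families]\label{lem:families}\
 \begin{enumerate}
  \item Let $b_0$ lie on no wall, and let $\eta$ be a K\"ahler form on a model of $b_0$. For $b$ near $b_0$, there are models on the same manifold whose forms $\Omega_b$ depend smoothly on $b$ and for which $(\Re\Omega_b,\Im\Omega_b,\eta)$ is admissible.
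  \item Good classes are dense in $\mathcal{Q}$.
  \item $\mathcal{C}(v,b,F)$ depends only on the component of $\mathcal{Q}$ containing the good class $b$.
 \end{enumerate}
\end{lemma}

\begin{proof}
 \textbf{(i)} Let $\mathcal{D}$ be the part of the Kuranishi space on which $F$ has type $(1,1)$. Since $h^1(\mathcal{O}(F))=0$, the elliptic pencil deforms over $\mathcal{D}$. By (K2), this gives the models, and the triples are positive by continuity. Suppose $F$ is a sum of classes satisfying \eqref{eq:C}. They are effective by (K3), because $\eta$ tames the complex structure. As $F$ is nef and isotropic, they are all orthogonal to $F$. Thus, they are supported in fibers, which are irreducible. They are positive multiples of $F$, so there is only one of them.

 \textbf{(ii)} Every integral class orthogonal to $v$ and to an open subset of $\mathcal{Q}$ is a multiple of $F$. Hence, $\Pic=\Z F$ holds on a residual subset of $\mathcal{Q}$. Let $b_0$ belong to it and let $Z$ be its model. The surfaces with a cuspidal fiber form an analytic subset of $\mathcal{D}$. The map $b\mapsto[v+ib]$ embeds a neighborhood of $b_0$ as a totally real submanifold of real dimension $19=\dim_\C\mathcal{D}$. Such a submanifold meets a proper analytic subset in a nowhere dense set. It therefore suffices to find small deformations of $Z$ in $\mathcal{D}$ without cusps.

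 Choose a root $s$ with $s\cdot F=1$ and an area form $\sigma$ of total area $1$ on $\PP^1$. For $c\in\C$, the form $\Omega+c\,\pi^\ast\sigma$ defines a complex structure for which $\pi$ is still holomorphic (cf.\ \cite{Ver15}). For $c=-s\cdot[\Omega]$, the class $s$ has type $(1,1)$. It is effective by (K3) and contains a section. The fibers are irreducible, so we obtain a smooth Weierstrass fibration. A small change of its coefficients makes all zeros of the discriminant simple. This gives $(\Omega',\pi')$ arbitrarily close to $(\Omega+c\,\pi^\ast\sigma,\pi)$ with only nodal singular fibers. The forms $\Omega'-c\,\pi'^\ast\sigma$ define the desired deformations of $Z$.

 \textbf{(iii)} By (i) and Theorem \ref{thm:cont}, each point outside the walls has a neighborhood on whose good classes $\mathcal{C}$ is constant. By (ii), $\mathcal{C}$ is constant on the good classes of each chamber. Two adjacent chambers are exchanged by the reflection in a root orthogonal to $v$ and $F$, and this isometry does not change $\mathcal{C}$.
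\end{proof}

\subsection*{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{thm:A}]
 Normalize the fibration by Lemma \ref{lem:normal} and put $v\coloneqq[\omega]$. Given a partner $\beta$, let $b\in\mathcal{Q}$ be the normalized projection of $[\beta]$ to $v^\perp$. By Proposition \ref{prop:partner}, these classes fill an open subset of $\mathcal{Q}$. By Lemma \ref{lem:families} (ii), we can choose $\beta$ such that $b$ is good. The only integral classes orthogonal to $v$ and $[\beta]$ are then the multiples of $F$. Hence, the triple $(\omega,\beta,\eta)$ from Proposition \ref{prop:eta} is admissible, and it is fibered by $\pi$.

 The form $\omega+i\eta$ makes $X$ a complex K3 surface. Since the triple is positive, $\beta$ tames this complex structure or its conjugate. Call the tamed one $I$ and write
 \begin{gather*}
  [\beta]=k+c_1[\omega]+c_2[\eta],\quad k\in H^{1,1}(X,I).
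 \end{gather*}
 Positivity of the triple gives $k^2>0$. Taming implies that $k$ is positive on curves and on K\"ahler classes. By (K1), $k$ contains a K\"ahler form $\kappa$ whose square is a constant multiple of $\omega^2$. Set
 \begin{gather*}
  \beta_1\coloneqq\kappa+c_1\omega+c_2\eta,\quad\beta_t\coloneqq(1-t)\beta+t\beta_1.
 \end{gather*}
 All $\beta_t$ are cohomologous and tame $I$, so $(\omega,\beta_t,\eta)$ is a path of admissible triples.

 At $t=1$, the Gram matrix of the triple relative to $\omega^2$ is constant. Thus, $f$ and $g$ in \eqref{eq:fg} are constant and $J_1$ is integrable. The function $f$ is positive, since it never vanishes along the path and equals $1/c_p$ near the singular fibers at $t=0$. Consequently, $[\Omega_{J_1}]=v+ib$ and $\Pic(X,J_1)=\Z F$. As $[\eta]\cdot F>0$, the class $F$ is effective and nef. Hence, $(X,J_1)$ is the model of the good class $b$, and the triple at $t=1$ is fibered. By Theorem \ref{thm:cont},
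 \begin{gather}\label{eq:class}
  (X,\omega,\pi)\in\mathcal{C}(v,b,F).
 \end{gather}
 Concatenating the deformations and applying Moser's argument gives a path $\pi_t$ for the original symplectic form. Its endpoint is isomorphic to a holomorphic fibration, hence holomorphic itself.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
 Every nodal sphere $B$ is the base of a nodal fibration, and a nodal slide is realized by a path of such fibrations on a fixed symplectic manifold (cf.\ \cite{Sym03}, Sections 5 and 6). The Leray spectral sequence identifies $L(B)$ with $F^\perp/F$ and $v(B)$, up to sign, with the class of $[\omega]$. This shows that slides preserve the period.

 Conversely, let $\phi:L(B)\to L(B')$ be an isometry respecting the periods. Choose nodal fibrations over $B$ and $B'$ and roots $s,s'$ with $s\cdot F=s'\cdot F'=1$. Adding the pullback of a two-form with compact support in $B_0$ changes $[\omega]$ by a multiple of $F$ and does not change the affine structure. We can therefore assume $[\omega]\cdot s=0$ and, likewise, $[\omega']\cdot s'=0$. The classes $s$ and $F$ span a unimodular lattice whose orthogonal complement is $L(B)$. Hence, $\phi$ has two extensions $\phi_\pm:H^2(X,\Z)\to H^2(X',\Z)$ with
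 \begin{gather*}
  \phi_\pm(s)=\pm s',\quad\phi_\pm(F)=\pm F',\quad\phi_\pm[\omega]=[\omega']\eqqcolon v'.
 \end{gather*}
 Let $b$ and $b'$ be good classes for the two fibrations as in \eqref{eq:class}. By invariance under isometries and \eqref{eq:conj}, the first fibration belongs to both
 \begin{gather*}
  \mathcal{C}(v',\phi_+b,F')\quad\text{and}\quad\mathcal{C}(v',-\phi_-b,F').
 \end{gather*}
 The classes $\phi_+b$ and $-\phi_-b$ are opposite modulo $F'$, so one of them lies in the component of $b'$. By Lemma \ref{lem:families} (iii), the two fibrations are equivalent. By Lemma \ref{lem:slides}, $B$ and $B'$ are related by nodal slides and an isomorphism.

 Lastly, let $v\in\Lambda_{2,18}\otimes\R$ have positive square. Lift it to $F^\perp\subset\Lambda\otimes\R$ and choose a good class $b$. The base of its model has period $v$. This proves surjectivity and the last assertion.
\end{proof}

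\begin{proof}[Proof of Theorem \ref{thm:C}]
 Scale $\kappa$ such that $[\kappa]^2=[\Im\Omega]^2$ and put $v\coloneqq[\Im\Omega]$, $b\coloneqq[\kappa]$. A non-zero isotropic class is not orthogonal to a positive three-plane, so we can choose $\eta=\pm\Re\Omega$ with $[\eta]\cdot F>0$. Let $\kappa_0$ be the Ricci-flat form in $b$. The form $\Im\Omega+i\kappa_0$ defines a K3 surface with K\"ahler form $\eta$ or $-\eta$. After replacing $(\kappa,\kappa_0,b)$ by their negatives if necessary, we may assume that it is $\eta$.

 By assumption, the Picard group of this surface contains no roots. Hence, $F$ is nef, the surface is a model of $b$, and $b$ lies on no wall. By Lemma \ref{lem:families} (i) and (ii), the triple $(\Im\Omega,\kappa_0,\eta)$ is admissible and joined to a fibered triple through admissible ones. Linear interpolation between $\kappa_0$ and $\kappa$ joins it to $(\Im\Omega,\kappa,\eta)$. The theorem now follows from Corollary \ref{cor:fill} and Lemma \ref{lem:curves} (ii).
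\end{proof}

\section{Outlook}

Theorem \ref{thm:B} says that the space of nodal spheres with a given period is connected. We have not determined its higher homotopy. The convex choices in the proof of Theorem \ref{thm:A} can be made in families, but cuspidal fibers can no longer be avoided once there are two parameters. Understanding them would describe all relations between nodal slides. A second problem is to remove the assumption on roots in Theorem \ref{thm:C}, which requires control of reducible curves. Finally, our method relies on positivity of intersections, and we do not know an analogue of Theorem \ref{thm:A} in higher dimensions.

\appendix
\section{The Ooguri--Vafa Model}\label{app:OV}

In this part, we extract from \cite[Section 3]{GW00} the statement used in Section \ref{sec:integrable}. Consider a normalized singular fiber as in Lemma \ref{lem:normal}. The function $\tau-\frac{1}{2\pi i}\log w$ is holomorphic near $0$, so we can fix $r$ with $\Im\tau\geq1$ for $0<|w|\leq2r$.

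\begin{lemma}[Local solution]\label{lem:OV}
 For small $\eps>0$, there is a K\"ahler form $\eta_{p,\eps}$ over $|w|<2r$ with $\eta_{p,\eps}^2=\omega^2$ and the following properties:
 \begin{enumerate}
  \item Over $r/2\leq|w|\leq r$, we have
  \begin{gather*}
   \eta_{p,\eps}=\eps\,d\theta_1\wedge d\theta_2+\eps^{-1}\Im\tau\,dw_1\wedge dw_2+d\mu_\eps,
  \end{gather*}
  where $\|\mu_\eps\|_{C^k}\leq C_ke^{-c/\eps}$ for all $k$ and some $c>0$.
  \item The triple $(\omega,\Im\Omega_p,\eta_{p,\eps})$ is polynomially bounded over $|w|\leq r$.
 \end{enumerate}
\end{lemma}

\begin{proof}
 \textbf{Step 1: Construction.} On $\{|w|<2r\}\times\R/\eps\Z$ with coordinates $(w_1,w_2,s)$, define
 \begin{gather*}
  V\coloneqq\frac{\Im\tau}{\eps}+\partial_sW,\quad W\coloneqq\frac{1}{2\pi^2}\sum_{m\geq1}\frac{(-1)^m}{m}K_0\Big(\frac{2\pi m|w|}{\eps}\Big)\sin\frac{2\pi ms}{\eps},
 \end{gather*}
 where $K_0$ is the modified Bessel function. This is the Fourier expansion of a harmonic function with a single pole $1/(4\pi\varrho)$, where $\varrho$ is the distance to $(0,\eps/2)$. For $|w|\geq\eps$, we have $|\partial_sW|\leq(\pi\eps)^{-1}\sum_mK_0(2\pi m)<1/(2\eps)$. By the minimum principle, $V\geq1/(2\eps)$ everywhere.

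 Take an $\R/\Z$-bundle with connection $\alpha$ and curvature $d\alpha=-\ast dV$, and add one point over the pole. The Gibbons--Hawking forms
 \begin{gather*}
  \Omega'\coloneqq dw\wedge(\alpha+iV\,ds),\quad\eta'\coloneqq\alpha\wedge ds+V\,dw_1\wedge dw_2
 \end{gather*}
 define a smooth hyperk\"ahler structure. The map $w$ is an elliptic fibration with one nodal fiber, and $\alpha$ can be chosen such that its periods are $1$ and $\tau$ (cf.\ \cite[Proposition 3.2]{GW00}).\\

 \noindent\textbf{Step 2: Identification.} By symmetry, $\alpha$ is flat over the disk $s=0$. A flat section over this disk is holomorphic. Put $t\coloneqq s/\eps$. For $w\neq0$, there is a fiber coordinate $\theta$ vanishing on this section with
 \begin{gather*}
  \alpha=d\theta+\Re\tau\,dt+\partial_1W\,dw_2-\partial_2W\,dw_1,
 \end{gather*}
 because both sides have the same curvature. A direct computation gives
 \begin{gather*}
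  \Omega'=dw\wedge d(\theta+\tau t+iW).
 \end{gather*}
 Setting $\zeta=\theta+\tau t+iW$ identifies the two fibrations, their sections, and their holomorphic forms over $w\neq0$. Both fibrations are smooth Weierstrass models, so the identification extends over $w=0$. We let $\eta_{p,\eps}$ be the image of $\eta'$.

 Let $U$ be the primitive of $W$ in $s$ with mean zero. Since $U$ is harmonic,
 \begin{gather*}
  \eta'=\eps\,d\theta\wedge dt+\eps^{-1}\Im\tau\,dw_1\wedge dw_2+d(\partial_2U\,dw_1-\partial_1U\,dw_2).
 \end{gather*}
 Over the annulus, $W$ and $U$ are exponentially small with all derivatives. The same holds for the difference of the coordinates $(\theta,t)$ and $(\theta_1,\theta_2)$. The homotopy formula for the straight-line homotopy between them proves (i).\\

 \noindent\textbf{Step 3: Bounds.} The series and Harnack's inequality give $V\leq C\eps^{-1}\log(1/\eps)$ for $\varrho\geq\eps/16$. All derivatives of the harmonic function $V$ are therefore polynomially bounded for $\varrho\geq\eps/10$. On small balls, $\alpha$ is the sum of $d\theta$ and a radial primitive of $-\ast dV$, and $\omega^2=2V\,dw_1\wedge dw_2\wedge\alpha\wedge ds$. This gives the required charts around points with $\varrho\geq\eps/8$.

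 For $\varrho\leq\eps/2$, the function $V-1/(4\pi\varrho)$ is harmonic. By the maximum principle, it is positive and at most $C\eps^{-1}\log(1/\eps)$. The Gibbons--Hawking triple of $1/(4\pi\varrho)$ is the flat triple on $\C^2$, fibered by the Hopf map. For $\varrho\leq\eps/4$, our triple differs from it by forms which are polynomially bounded in the flat coordinates. The ratio of the two volume forms is $4\pi\varrho V\geq1$. This proves (ii).
\end{proof}

\end{document}
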